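\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Khr}{Khr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\HFK}{\widehat{HFK}}
\DeclareMathOperator{\HFL}{\widehat{HFL}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}

\title{Khovanov homology detects the torus links $T(3,3k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Khovanov homology with $\bZ/2$--coefficients detects the torus link $T(3,3k)$ for every $k\neq 0$. The main tool is a lower bound for the rank of Khovanov homology in terms of the multi-variable Alexander polynomial.
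\end{abstract}

\maketitle

\section{Introduction}

Khovanov homology \cite{Kh} is a bi-graded invariant of oriented links in $S^3$ whose Euler characteristic is the Jones polynomial. It is said to \emph{detect} a link if no other link has the same bi-graded homology. The first such result, for the unknot, is due to Kronheimer and Mrowka \cite{KM}. It was followed by results for unlinks \cite{BS}, the Hopf links \cite{BSX}, the trefoils \cite{BaS} and the cinquefoils \cite{BHS}, and by the classification of the links of minimal rank \cite{XZ1}.

Li, Xie and Zhang \cite{LXZ} proved that Khovanov homology detects the link L7n1 and the union of a trefoil with its meridian. Their method, like that of \cite{Mar,XZ2}, bounds the rank of link Floer homology by the rank of Khovanov homology, and then lists the Alexander polynomials that fit under the bound. Arguments of this kind have dealt with several other small links, among them $T(3,3)$ \cite{XZ2}, $T(2,6)$ \cite{Mar}, $T(2,8)$ and $T(2,10)$ \cite{BD}, and L6a2 and L9n15 \cite{Bin}. The case analysis grows with the rank, so these results were obtained one link at a time. They leave open the following question, which for knots is the subject of a conjecture of Chernov and Maguire \cite{CM}.

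\begin{Question}\label{q_torus}
Does Khovanov homology detect every torus link?
\end{Question}

This paper gives a positive answer for all torus links on three strands that are not knots. The argument needs more than one component, and it does not settle Question \ref{q_torus} for $T(2,2g+1)$ or for any other torus knot.

Let $\sigma_1,\sigma_2$ be the standard generators of the braid group on three strands. We orient $T(3,3k)$ as the closure of $(\sigma_1\sigma_2)^{3k}$, so that any two of its components have linking number $k$.

\begin{Theorem}\label{thm_main}
Let $k\neq 0$ be an integer and let $L\subset S^3$ be an oriented link such that
$$\Kh(L;\bZ/2)\cong \Kh(T(3,3k);\bZ/2)$$
as bi-graded groups. Then $L$ is isotopic to $T(3,3k)$ as an oriented link.
\end{Theorem}

The homological width of $T(3,3k)$ tends to infinity with $|k|$ \cite{Tur}. Hence Theorem \ref{thm_main} gives detected prime links of arbitrarily large width. The case $|k|=1$ is contained in \cite{XZ2}. The finer multi-graded link Floer homology was known to detect $T(n,n)$ \cite{BM}, but the spectral sequences from Khovanov homology do not preserve the Alexander gradings used there.

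The first ingredient of the proof is an inequality that holds for all links with at least two components. For a Laurent polynomial $f$, write $\|f\|$ for the sum of the absolute values of its coefficients. Let $\Delta_L(T_1,\dots,T_n)$ be the multi-variable Alexander polynomial of $L$. The Euler characteristic of link Floer homology gives the lower bound $\|\Delta_L\cdot\prod_i(T_i-1)\|$ for its rank, and this is the bound used in \cite{LXZ,XZ2}. A great deal of cancellation can occur in that product. We show that the cancellation does not lower the rank.

\begin{Proposition}\label{prop_inequality}
If $L$ has $n\ge 2$ components, then
$$\dim_{\bZ/2}\HFL(L;\bZ/2)\ge 2^n\,\|\Delta_L\|
\quad\text{and}\quad
\rank_{\bZ/2}\Kh(L;\bZ/2)\ge 4\,\|\Delta_L\|.$$
\end{Proposition}

In particular, the Khovanov homology of a 2-component link has rank at least four times the absolute value of the linking number.

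The second ingredient recovers the Alexander gradings. When the rank is as small as Proposition \ref{prop_inequality} allows, the first three derivatives of the Jones polynomial $V_L(t)$ at $t=1$ control the second moments of the exponents of the Alexander polynomials of the 2-component sublinks. For $T(3,3k)$ these moments are extremal. This leads to the following statement.

\begin{Proposition}\label{prop_rigidity}
Let $k\ge1$, and let $L$ be an oriented 3-component link such that
\begin{enumerate}
\item $\dim_{\bZ/2}\HFL(L;\bZ/2)\le 16k+8$,
\item $\dim_{\bZ/2}\HFL(J;\bZ/2)\le 4k$ for every 2-component sublink $J$ of $L$,
\item $V_L(t)-V_{T(3,3k)}(t)$ is divisible by $(t-1)^4$.
\end{enumerate}
Then $L$ is isotopic to $T(3,3k)$ as an oriented link.
\end{Proposition}

Proposition \ref{prop_inequality} is proved in Section \ref{sec_floer}, and Proposition \ref{prop_rigidity} in Section \ref{sec_rigidity}. In Section \ref{sec_main} we deduce Theorem \ref{thm_main} using the spectral sequences of Batson--Seed \cite{BS} and Nahm \cite{Nah}.

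\section{Link Floer homology}\label{sec_floer}

This section collects the properties of link Floer homology that we need and proves a graded version of Proposition \ref{prop_inequality}. From now on $\bF=\bZ/2$, and all homology groups have coefficients in $\bF$ unless stated otherwise.

Let $L=K_1\cup\cdots\cup K_n$ be an oriented link with $n\ge2$. The group $\HFL(L)$ of \cite{OS2} has a Maslov grading and an Alexander multi-grading $a=(a_1,\dots,a_n)\in(\frac12\bZ)^n$. We write $\HFL(L,a)$ for the summand in multi-grading $a$, and call the set of $a$ for which it is non-zero the \emph{support}. The support is invariant under $a\mapsto -a$, and
\begin{equation}\label{eq_euler}
\sum_a\chi\big(\HFL(L,a)\big)\,T^a=\pm\,\Delta_L(T_1,\dots,T_n)\prod_{i=1}^n\big(T_i^{1/2}-T_i^{-1/2}\big),
\end{equation}
where $T^a=T_1^{a_1}\cdots T_n^{a_n}$. Here and below $\Delta_L$ is normalized to be symmetric up to sign under $T^a\mapsto T^{-a}$, so its exponents may be half-integers.

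Let $M$ be the exterior of $L$. We identify $H^1(M;\bR)\cong H_2(M,\partial M;\bR)$ with $\bR^n$ by evaluating on the oriented meridians. Let $\theta$ be the Thurston semi-norm on this space, and put $|h|_1=\sum_i|h_i|$.

\begin{Proposition}[{\cite[Theorem 1.1]{OS3}}]\label{prop_norm}
Suppose no component of $L$ bounds a disk disjoint from the other components. Then for every $h\in\bR^n$,
$$2\max\big\{\langle h,a\rangle:\HFL(L,a)\neq0\big\}=\theta(h)+|h|_1.$$
\end{Proposition}

For a 2-component link $J=K_1\cup K_2$, there is a spectral sequence from $\HFL(J)$ to $\HFK(K_1)\otimes\bF^2$ that preserves the first Alexander grading up to a shift by $\frac12\lk(K_1,K_2)$ \cite[Proposition 7.1]{OS2}. Knot Floer homology detects the genus \cite{OS1}, so the symmetry of the support gives the following.

\begin{Proposition}\label{prop_genus}
The support of $\HFL(K_1\cup K_2)$ contains a point $a$ with
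$$a_1\ge g(K_1)+\tfrac12|\lk(K_1,K_2)|.$$
\end{Proposition}

The comparison with Khovanov homology is due to Dowlin \cite{Dow} for rational coefficients and to Nahm for $\bF$--coefficients. We write $\Khr$ for reduced Khovanov homology.

\begin{Proposition}[{\cite[Corollary 1.4]{Nah}}]\label{prop_nahm}
Every $n$--component link $L$ satisfies
$$\dim_\bF\HFL(L)\le 2^{n-1}\dim_\bF\Khr(L).$$
\end{Proposition}

We now state the result of this section.

\begin{Proposition}\label{prop_graded}
Let $L$ have $n\ge2$ components, and write $\Delta_L=\sum_s c_sT^s$. Then for every multi-grading $a$,
$$\dim_\bF\HFL(L,a)\ \ge\ b_L(a):=\sum_{\epsilon\in\{\pm1/2\}^n}|c_{a-\epsilon}|.$$
\end{Proposition}

The idea is to twist the coefficients so that the basepoint maps of Sarkar \cite{Sar} and Zemke \cite{Zem} generate a Clifford algebra. Twisted coefficients that distinguish the two kinds of boundary degeneration were used for knot Floer homology by Baldwin and Levine \cite{BL}. The closely related homological action was used to detect split links in \cite{LS,Wan}.

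Choose a weakly admissible Heegaard diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,\mathbf w,\mathbf z)$ for $L$, with one pair of basepoints $w_i,z_i$ on each $K_i$, and a generic path of almost complex structures. Let $A_i$ and $B_i$ be the components of $\Sigma\setminus\boldsymbol\alpha$ and $\Sigma\setminus\boldsymbol\beta$ that contain $w_i$ and $z_i$. They contain no other basepoints.

Regard $A_i$ and $B_i$ as 2-chains. Since $n\ge2$, the boundary of $A_i$ is a non-zero combination of $\alpha$--curves, while the boundary of $B_i$ is a combination of $\beta$--curves. So $A_i\neq B_i$. We can therefore choose a homomorphism $\omega$ from the group of 2-chains to $\bZ$ with $\omega(A_i)\neq\omega(B_i)$ for every $i$. In the field $\bK=\bF(t)$, put
$$\kappa_i=t^{\omega(A_i)}+t^{\omega(B_i)}\neq0.$$

On the free $\bK[[U_1,V_1,\dots,U_n,V_n]]$--module generated by $\mathbb T_\alpha\cap\mathbb T_\beta$, define
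$$D\mathbf x=\sum_{\mathbf y}\ \sum_{\substack{\phi\in\pi_2(\mathbf x,\mathbf y)\\ \mu(\phi)=1}}\#\widehat{\mathcal M}(\phi)\;t^{\omega(\phi)}\prod_{i=1}^nU_i^{n_{w_i}(\phi)}V_i^{n_{z_i}(\phi)}\cdot\mathbf y,$$
where $\omega(\phi)$ is the value of $\omega$ on the domain of $\phi$. By admissibility, the coefficient of each monomial in the $U_i$ and $V_i$ is a finite sum.

\begin{Lemma}\label{lem_curvature}
We have $D^2=\sum_i\kappa_iU_iV_i\cdot\mathrm{id}$.
\end{Lemma}

\begin{proof}
Let $\psi\in\pi_2(\mathbf x,\mathbf y)$ have Maslov index $2$. The ends of $\widehat{\mathcal M}(\psi)$ are described in \cite[Theorem 5.5 and the proof of Lemma 4.3]{OS2}. They are the broken flow lines of total class $\psi$, together with boundary degenerations. For $n\ge2$, the number of boundary degenerations is odd if $\mathbf x=\mathbf y$ and the domain of $\psi$ is one of the $A_i$ or one of the $B_i$, and there are none otherwise. Hence the number of broken flow lines in the class $\psi$ is odd exactly in these cases.

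The weight of a broken flow line in $D^2$ depends only on its total class. The weights of $A_i$ and $B_i$ are $t^{\omega(A_i)}U_iV_i$ and $t^{\omega(B_i)}U_iV_i$. Summing over $\psi$ gives the formula.
\end{proof}

Expand $D$ as
$$D=\partial+\sum_iU_i\Phi_i+\sum_iV_i\Psi_i+(\text{terms of degree at least }2),$$
where $\partial,\Phi_i,\Psi_i$ are endomorphisms of the $\bK$--vector space spanned by $\mathbb T_\alpha\cap\mathbb T_\beta$. All of them reverse the parity of the Maslov grading. The map $\partial$ preserves the Alexander multi-grading. The map $\Phi_i$ raises $a_i$ by one and $\Psi_i$ lowers it by one, and both preserve $a_j$ for $j\neq i$.

The terms of degree $0$ and $1$ in Lemma \ref{lem_curvature} say that $\partial^2=0$ and that $\Phi_i,\Psi_i$ are chain maps. Let $H=\bigoplus_aH_a$ be the homology of $\partial$. The terms of degree $2$ say that on $H$,
\begin{equation}\label{eq_clifford}
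\Phi_i^2=\Psi_i^2=0,\qquad \Phi_i\Psi_i+\Psi_i\Phi_i=\kappa_i,
\end{equation}
and that operators with different indices commute.

\begin{Lemma}\label{lem_free}
Let $E=\bigcap_i\ker\Phi_i\subset H$. For $S\subset\{1,\dots,n\}$, the map $\Psi_S=\prod_{i\in S}\Psi_i$ is injective on $E$, and $H=\bigoplus_S\Psi_S(E)$.
\end{Lemma}

\begin{proof}
For $v\in H$, equation \eqref{eq_clifford} gives $\kappa_1v=\Phi_1\Psi_1v+\Psi_1\Phi_1v$. The first term lies in $\ker\Phi_1$ and the second in $\Psi_1(\ker\Phi_1)$. On $\ker\Phi_1$ we have $\Phi_1\Psi_1=\kappa_1\neq0$. Hence $\Psi_1$ is injective there, and
$$H=\ker\Phi_1\oplus\Psi_1(\ker\Phi_1).$$
The operators with indices $2,\dots,n$ commute with $\Phi_1$ and $\Psi_1$, so they act on $\ker\Phi_1$. The lemma follows by induction on $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_graded}]
The matrix of $\partial$ has entries in $\bF[t,t^{-1}]$, and setting $t=1$ gives the complex that computes $\HFL(L)$. The rank of a matrix cannot increase under specialization. Therefore
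$$\dim_\bF\HFL(L,a)\ge\dim_\bK H_a\quad\text{and}\quad\chi\big(\HFL(L,a)\big)=\chi(H_a)$$
for every $a$.

The subspace $E$ is graded by the Alexander multi-grading and by the Maslov parity. Let $E_s$ be its summand in multi-grading $s+(\frac12,\dots,\frac12)$. By Lemma \ref{lem_free},
$$\dim_\bK H_a=\sum_{\epsilon\in\{\pm1/2\}^n}\dim_\bK E_{a-\epsilon},$$
and
$$\sum_a\chi(H_a)T^a=\Big(\sum_s\chi(E_s)T^s\Big)\prod_{i=1}^n\big(T_i^{1/2}-T_i^{-1/2}\big).$$
Comparing with \eqref{eq_euler}, we find $\chi(E_s)=\pm c_s$. Hence $\dim_\bK E_s\ge|c_s|$, and the result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_inequality}]
We have $\sum_ab_L(a)=2^n\|\Delta_L\|$, which gives the first inequality. By \cite[Corollary 3.2.C]{Shu},
\begin{equation}\label{eq_reduced}
\dim_\bF\Kh(L)=2\dim_\bF\Khr(L).
\end{equation}
The second inequality now follows from the first and Proposition \ref{prop_nahm}.
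\end{proof}

\section{Proof of Proposition \ref{prop_rigidity}}\label{sec_rigidity}

We first determine the Alexander polynomials of the 2-component sublinks of $L$, then that of $L$, and finally the Thurston norm of $L$ on a plane. Fix $k\ge1$, and let
$$I=\Big\{-\frac{k-1}2,\ -\frac{k-3}2,\ \dots,\ \frac{k-1}2\Big\},\qquad \rho=\sum_{j\in I}j^2.$$
The set $I$ has $k$ elements. We write $\nabla_m(J)$ for the coefficient of $z^m$ in the Conway polynomial of a knot or link $J$.

We use two classical results. The first is stated in the symmetric normalization.

\begin{Theorem}[\cite{Tor}]\label{thm_torres}
If $J=K_1\cup K_2$ has linking number $l$, then
$$\Delta_J(x,1)=\pm\,\frac{x^{l/2}-x^{-l/2}}{x^{1/2}-x^{-1/2}}\,\Delta_{K_1}(x).$$
If $L=K_1\cup K_2\cup K_3$ and $l_i=\lk(K_i,K_3)$ for $i=1,2$, then
$$\Delta_L(x,y,1)=\pm\big(x^{l_1/2}y^{l_2/2}-x^{-l_1/2}y^{-l_2/2}\big)\,\Delta_{K_1\cup K_2}(x,y).$$
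\end{Theorem}

\begin{Theorem}[\cite{KMT}]\label{thm_vassiliev}
Let $v$ be a rational-valued Vassiliev invariant of ordered oriented links $K_1\cup K_2\cup K_3$.
\begin{enumerate}
\item If $v$ has order at most $1$, it is an affine function of the linking numbers.
\item If $v$ has order at most $2$, it is a polynomial in the linking numbers plus a linear combination of the $\nabla_2(K_i)$.
\item If $v$ has order at most $3$, then on links with unknotted components it is a polynomial in the linking numbers plus a linear combination of the $\nabla_3(K_i\cup K_j)$.
\end{enumerate}
\end{Theorem}

\begin{Lemma}\label{lem_jones}
Let $L=K_1\cup K_2\cup K_3$ satisfy Condition (3) of Proposition \ref{prop_rigidity}.
\begin{enumerate}
\item The three linking numbers of $L$ add up to $3k$.
\item If they all equal $k$, then $\sum_i\nabla_2(K_i)=0$.
\item If in addition every $K_i$ is an unknot, then
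$$\sum_{i<j}\nabla_3(K_i\cup K_j)=3\,\nabla_3(T(2,2k)).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
The coefficient $v_m(L)$ of $u^m$ in $V_L(e^u)$ is a Vassiliev invariant of order at most $m$. By assumption, $v_m(L)=v_m(T(3,3k))$ for $m\le3$. The components of $T(3,3k)$ are unknots, and its 2-component sublinks are copies of $T(2,2k)$. By Theorem \ref{thm_vassiliev}, it suffices to check that in each of the following cases the three coefficients are equal and non-zero: those of the linking numbers in $v_1$, those of the $\nabla_2(K_i)$ in $v_2$, and those of the $\nabla_3(K_i\cup K_j)$ in $v_3$.

To compute them, compare the 3-component unlink with the split union of an unlink and, respectively, a Hopf link, a trefoil or a Whitehead link. The Jones polynomial does not depend on the ordering of the components, so the three coefficients are equal in each case. For suitable chiralities, the differences between the Jones polynomials of these three links and those of the unlinks with the same number of components are
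$$-t^{-1/2}(t^3-1),\qquad -(t-1)(t^3-1),\qquad t^{-3/2}(t-1)^2(t^3-1).$$
They vanish at $t=1$ to order exactly $1$, $2$ and $3$. Adding a split unknot multiplies them by $-t^{1/2}-t^{-1/2}$, which does not vanish at $t=1$. Hence the coefficients are non-zero.
\end{proof}

The next lemma shows that the values in Lemma \ref{lem_jones} are extremal.

\begin{Lemma}\label{lem_two}
Let $J=K_1\cup K_2$ satisfy $\dim_\bF\HFL(J)\le4k$. Then $|\lk(K_1,K_2)|\le k$. If $\lk(K_1,K_2)=k$, the following also hold.
\begin{enumerate}
\item For $i=1,2$ we have $\nabla_2(K_i)\ge0$, and equality implies that $K_i$ is an unknot.
\item If $K_1$ and $K_2$ are unknots, then $\nabla_3(J)\le2\rho$, with equality if and only if
$$\Delta_J(x,y)=\pm\sum_{j\in I}(xy)^j.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
By Theorem \ref{thm_torres} and Proposition \ref{prop_inequality},
$$|\lk(K_1,K_2)|=|\Delta_J(1,1)|\le\|\Delta_J\|\le k.$$
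Suppose $\lk(K_1,K_2)=k$, and choose the sign of $\Delta_J$ so that $\Delta_J(1,1)=k$. Then all the coefficients of $\Delta_J$ are non-negative, and we can write
$$\Delta_J(x,y)=\sum_{m=1}^kx^{p_m}y^{q_m}.$$
Moreover $\sum_ab_J(a)=4k$, so equality holds in Proposition \ref{prop_graded} for every $a$. Thus the support of $\HFL(J)$ consists of the points
\begin{equation}\label{eq_support}
\big(p_m\pm\tfrac12,\ q_m\pm\tfrac12\big),\qquad 1\le m\le k,
\end{equation}
with independent signs.

Normalize $\Delta_{K_1}$ to be symmetric with $\Delta_{K_1}(1)=1$. Theorem \ref{thm_torres} gives
\begin{equation}\label{eq_marginal}
\sum_{m=1}^kx^{p_m}=\Delta_{K_1}(x)\sum_{j\in I}x^j.
\end{equation}
In particular the $p_m$ lie in $I+\bZ$. Modulo $x^k-1$, the sum $\sum_{j\in I}x^j$ is unchanged by multiplication by $x$, so the right-hand side of \eqref{eq_marginal} is congruent to this sum. It follows that the $p_m$ are distinct modulo $k$, and hence distinct.

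Now put $x=e^u$ in \eqref{eq_marginal}. Since $\Delta_{K_1}(e^u)=1+\nabla_2(K_1)u^2+O(u^4)$, the coefficients of $u^2$ give
$$\sum_{m=1}^kp_m^2=\rho+2k\,\nabla_2(K_1).$$
Among the $k$--element subsets of $I+\bZ$, the set $I$ is the only one that minimizes the sum of squares. Hence $\nabla_2(K_1)\ge0$, with equality exactly when $\{p_1,\dots,p_k\}=I$. In that case \eqref{eq_support} shows that $a_1\le k/2$ on the support of $\HFL(J)$, and Proposition \ref{prop_genus} gives $g(K_1)=0$. The same argument applies to $K_2$. This proves (1).

Suppose both components are unknots, so that $\{p_m\}=\{q_m\}=I$. The Conway polynomial of $J$ at $z=t^{1/2}-t^{-1/2}$ equals $z\,\Delta_J(t,t)$. Putting $t=e^u$ and using $z^2=u^2+O(u^4)$, we obtain
$$\nabla_3(J)=\frac12\sum_{m=1}^k(p_m+q_m)^2=2\rho-\frac12\sum_{m=1}^k(p_m-q_m)^2.$$
This proves (2).
\end{proof}

For the rest of this section, $L=K_1\cup K_2\cup K_3$ satisfies the three conditions of Proposition \ref{prop_rigidity}.

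\begin{Lemma}\label{lem_alexander}
The components of $L$ are unknots, and any two of them have linking number $k$. Moreover $\|\Delta_L\|=2k$, and every monomial of $\Delta_L(x,y,z)$ is a power of $xyz$.
\end{Lemma}

\begin{proof}
Lemma \ref{lem_two} applies to each 2-component sublink of $L$. We combine it with the three parts of Lemma \ref{lem_jones} in turn.

The linking numbers are at most $k$ and add up to $3k$, so they all equal $k$. The numbers $\nabla_2(K_i)$ are then non-negative and add up to $0$, so every $K_i$ is an unknot. Finally, the Alexander polynomial of $T(2,2k)$ is $\pm\sum_{j\in I}(xy)^j$, so $\nabla_3(T(2,2k))=2\rho$. The numbers $\nabla_3(K_i\cup K_j)$ are at most $2\rho$ and add up to $6\rho$, so they all equal $2\rho$. Therefore every 2-component sublink of $L$ has Alexander polynomial $\pm\sum_{j\in I}(xy)^j$.

Theorem \ref{thm_torres} now gives
\begin{equation}\label{eq_specialization}
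\Delta_L(x,y,1)=\pm\sum_{j\in I}\big((xy)^{j+k/2}-(xy)^{j-k/2}\big).
\end{equation}
The exponents $j+k/2$ are positive and the exponents $j-k/2$ are negative, so \eqref{eq_specialization} has $2k$ distinct monomials.

On the other hand, Condition (1) and Proposition \ref{prop_inequality} give $\|\Delta_L\|\le2k+1$. Since $\Delta_L(1,1,1)=0$, the number $\|\Delta_L\|$ is even. Hence $\|\Delta_L\|=2k$, and no monomial of $\Delta_L$ is cancelled when we set $z=1$. So in each monomial of $\Delta_L$ the exponents of $x$ and $y$ are equal. Setting $y=1$ instead shows that the exponents of $x$ and $z$ are equal.
\end{proof}

Let $\Pi\subset\bR^3$ be the plane $h_1+h_2+h_3=0$. Lemma \ref{lem_alexander} says that the Alexander norm of $L$ vanishes on $\Pi$. Condition (1) leaves too little room for the Thurston norm to be larger.

\begin{Lemma}\label{lem_thurston}
The Thurston semi-norm $\theta$ of $L$ vanishes on $\Pi$.
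\end{Lemma}

\begin{proof}
Let $P$ be the set of multi-gradings $a$ with $b_L(a)\neq0$. By Proposition \ref{prop_graded} and Lemma \ref{lem_alexander},
\begin{equation}\label{eq_baseline}
\sum_{a\in P}\dim_\bF\HFL(L,a)\ge8\,\|\Delta_L\|=16k.
\end{equation}
Each point of $P$ is the sum of a multiple of $(1,1,1)$ and a point of $\{\pm\frac12\}^3$. Therefore
\begin{equation}\label{eq_P}
2\langle h,a\rangle\le|h|_1\qquad\text{for all }a\in P\text{ and }h\in\Pi.
\end{equation}
By \eqref{eq_euler}, the Euler characteristic of $\HFL(L,a)$ is zero for $a\notin P$. So each point of the support outside $P$ contributes at least $2$ to the dimension.

Suppose that $\theta$ does not vanish identically on $\Pi$. Its zero set in $\Pi$ is then contained in a line. The three lines $h_i=0$ cut $\Pi$ into six open sectors, on which the signs of $(h_1,h_2,h_3)$ follow six different patterns. Choose one class $h$ in each sector with $\theta(h)>0$, and choose a point $a(h)$ of the support at which $\langle h,\cdot\rangle$ is largest. The linking numbers of $L$ are non-zero, so Proposition \ref{prop_norm} applies and gives
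$$2\langle h,a(h)\rangle=\theta(h)+|h|_1>|h|_1.$$
By \eqref{eq_P}, we have $a(h)\notin P$.

These six points are distinct. Indeed, suppose $a(h)=a(h')$ for classes $h,h'$ in different sectors. Applying Proposition \ref{prop_norm} to $h+h'$ gives
$$\theta(h+h')+|h+h'|_1\ \ge\ 2\langle h+h',a(h)\rangle\ =\ \theta(h)+\theta(h')+|h|_1+|h'|_1.$$
This is impossible, because $\theta$ is subadditive and $|h+h'|_1<|h|_1+|h'|_1$.

Together with \eqref{eq_baseline}, we conclude that $\dim_\bF\HFL(L)\ge16k+12$. This contradicts Condition (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_rigidity}]
Let $M$ be the exterior of $L$. Let $\partial_iM$ be the boundary torus around $K_i$, with meridian $\mu_i$ and Seifert longitude $\lambda_i$. Since the linking numbers are non-zero, $M$ is irreducible and its boundary is incompressible.

A surface dual to an integral class $h$ meets $\partial_iM$ in the homology class
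$$h_i\lambda_i-k\Big(\sum_{j\neq i}h_j\Big)\mu_i.$$
For $h=(1,-1,0)$, these three classes are
\begin{equation}\label{eq_boundary}
\lambda_1+k\mu_1,\qquad-(\lambda_2+k\mu_2),\qquad0.
\end{equation}
By Lemma \ref{lem_thurston}, this class $h$ is represented by a properly embedded oriented surface whose components are spheres, tori, disks and annuli.

Discard the closed components and those with an inessential boundary curve. As $\partial M$ is incompressible, this removes all the disks, and every boundary curve that is removed is inessential. We are left with a union of annuli whose boundary curves are essential and still represent the classes \eqref{eq_boundary}.

If some $\partial_iM$ contains two oppositely oriented boundary curves, choose an adjacent such pair, join them by the annulus between them in $\partial_iM$, and push that annulus into $M$. The new component is an annulus or a torus, and in the second case we discard it. After finitely many steps, the curves on each torus are coherently oriented. The first two classes in \eqref{eq_boundary} are primitive. So exactly one curve remains on each of $\partial_1M$ and $\partial_2M$, and none remains on $\partial_3M$. These two curves therefore bound an annulus in $M$.

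It follows that $K_2$ is isotopic, in the complement of $K_1\cup K_3$ and preserving orientation, to the curve $\lambda_1+k\mu_1$. In other words, $L$ is obtained from $K_1\cup K_3$ by adding a parallel copy of $K_1$ with framing $k$.

The same argument for $h=(1,0,-1)$ shows that $K_3$ is a parallel copy of $K_1$ with framing $k$. Since $K_1$ is an unknot, $K_1\cup K_3$ is $T(2,2k)$. Adding a parallel copy with framing $k$ of one component of $T(2,2k)$ produces $T(3,3k)$.
\end{proof}

\section{Proof of the main theorem}\label{sec_main}

We now verify that a link with the Khovanov homology of $T(3,3k)$ satisfies the conditions of Proposition \ref{prop_rigidity}. To control sublinks we use the following consequence of the Batson--Seed spectral sequence. It is obtained by assigning weight $0$ to the components of $L'$ and weight $1$ to those of $L''$.

\begin{Theorem}[{\cite[Theorem 1.1]{BS}}]\label{thm_batson_seed}
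If a link $L$ is the union of two disjoint sublinks $L'$ and $L''$, then
$$\dim_\bF\Kh(L)\ge\dim_\bF\Kh(L')\cdot\dim_\bF\Kh(L'').$$
\end{Theorem}

The Khovanov homology of torus links on three strands was computed over $\mathbb Q$ by Turner \cite{Tur} and over $\bF$ by Benheddi \cite{Ben}; see also \cite{CLSS,Sch}. From this computation we need only the total dimension, which for $k\ge1$ is
\begin{equation}\label{eq_rank}
\dim_\bF\Kh(T(3,3k))=8k+4.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Taking the mirror image dualizes Khovanov homology, so we may assume that $k\ge1$.

The graded Euler characteristic gives $V_L=V_{T(3,3k)}$. An $n$--component link has $V(1)=(-2)^{n-1}$, so $L$ has three components. Thus Condition (3) of Proposition \ref{prop_rigidity} holds.

By \eqref{eq_rank} and \eqref{eq_reduced}, we have $\dim_\bF\Khr(L)=4k+2$. Proposition \ref{prop_nahm} then gives $\dim_\bF\HFL(L)\le16k+8$, which is Condition (1).

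Let $J$ be a 2-component sublink of $L$. The Khovanov homology of the remaining component has dimension at least $2$. By Theorem \ref{thm_batson_seed}, we have $\dim_\bF\Kh(J)\le4k+2$, so $\dim_\bF\Khr(J)\le2k+1$. This dimension has the same parity as $V_J(1)=-2$, and hence it is at most $2k$.Proposition \ref{prop_nahm} now gives $\dim_\bF\HFL(J)\le4k$, which is Condition (2). By Proposition \ref{prop_rigidity}, the link $L$ is isotopic to $T(3,3k)$.
\end{proof}

\begin{remark}
The proof uses much less than the bi-graded group. For $k\ge1$, it shows that $T(3,3k)$ is the only oriented link whose Khovanov homology over $\bF$ has rank at most $8k+4$ and whose Jones polynomial has the same value and the same first three derivatives at $t=1$ as that of $T(3,3k)$.
\end{remark}

\end{document}
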